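\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\bfa{{\mathbf a}}\def\bfc{{\mathbf c}}\def\bff{{\mathbf f}}\def\bfF{{\mathbf F}}
\def\bfh{{\mathbf h}}\def\bfi{{\mathbf i}}\def\bft{{\mathbf t}}
\def\bfx{{\mathbf x}}\def\bfy{{\mathbf y}}\def\bfz{{\mathbf z}}\def\bfzero{{\mathbf 0}}
\def\bfalp{{\boldsymbol\alpha}}\def\bfgam{{\boldsymbol\gamma}}\def\bfxi{{\boldsymbol\xi}}
\def\calB{{\mathscr B}}\def\calC{{\mathscr C}}\def\calE{{\mathscr E}}
\def\calL{{\mathscr L}}\def\calN{{\mathscr N}}\def\calV{{\mathscr V}}
\def\dbC{{\mathbb C}}\def\dbF{{\mathbb F}}\def\dbP{{\mathbb P}}
\def\dbR{{\mathbb R}}\def\dbT{{\mathbb T}}\def\dbZ{{\mathbb Z}}
\def\grJ{{\mathfrak J}}\def\grM{{\mathfrak M}}\def\grS{{\mathfrak S}}
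\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}
\def\d{{\,{\rm d}}}

\begin{document}
\title[Birch's theorem for sparse forms]{Birch's theorem for sparse forms\\ in polynomially many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We establish the Hardy-Littlewood asymptotic formula, the Hasse principle and weak approximation for every non-singular form of degree $k$ in $n$ variables having at most $n^A$ monomials, provided that $n\ge k^{50A^2}$. Earlier conclusions covering these forms require exponentially many variables. The proof rests on a way of accumulating savings from Vinogradov's mean value theorem in multidimensional Weyl sums that do not factorise. Systems of forms and linear spaces on hypersurfaces are also treated.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:1}
Two very different rates of growth occur when the circle method is applied to an equation of large degree $k$. For an arbitrary non-singular form, Birch \cite{Bir} requires more than $(k-1)2^k$ variables, because each differencing step halves the exponent saved. Browning and Prendiville \cite{BP} lowered this number to $(k-\frac12\sqrt k)2^k$, and Diao and Wurzinger \cite{DW} have very recently reached $2^{k+1}-3$. For a diagonal form, on the other hand, Vinogradov's mean value theorem yields an asymptotic formula with $O(k^2)$ variables (see \cite{Woo2012}, \cite{BDG}, \cite{Woo2019}). Parsell, Prendiville and Wooley \cite{PPW}, following Arkhipov, Chubarikov and Karatsuba \cite{ACK}, obtained near-optimal mean value estimates for general translation-dilation invariant systems, and for the principal monomial systems these have since been made sharp in \cite{GZ} and \cite{GZK}. Such estimates give polynomial bounds for equations that are sums of polynomials in disjoint sets of boundedly many variables.

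These polynomial bounds depend on the factorisation of the underlying exponential sum. Vinogradov's method saves a small power of the length $P$ in each factor, and the savings multiply to give the required total of $P^k$. When every variable interacts with every other there is only one factor. One nonetheless expects polynomially many variables to suffice. Hase-Liu \cite{HL} has confirmed this over $\dbF_q(t)$, when $q$ and the characteristic are large, by geometric means that have no counterpart over the rationals.

Our purpose is to show that the factorisation is unnecessary. We obtain a polynomial bound for every non-singular form having polynomially many monomials, with no condition on the shape of these monomials or on the manner in which they overlap.

We begin with a single form $F\in\dbZ[x_1,\ldots,x_n]$ of degree $k\ge3$. Given a box $\calB\subseteq[-1,1]^n$ with sides parallel to the axes, let $\calN(P)$ denote the number of integral zeros of $F$ in $P\calB$. We say that $F$ \emph{satisfies the Hardy-Littlewood formula} when, for some $\delta>0$ and every such box, one has
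\begin{equation}\label{1.1}
\calN(P)=\grS\grJ P^{n-k}+O(P^{n-k-\delta}),
\end{equation}
with the singular series $\grS$ and singular integral $\grJ$ absolutely convergent. Their definitions are recalled in \S\ref{sec:2}.

\begin{theorem}\label{theorem1.1}
Let $k\ge3$ and $A\ge1$, and let $F\in\dbZ[x_1,\ldots,x_n]$ be a non-singular form of degree $k$ having at most $n^A$ monomials. Suppose that $n\ge k^{50A^2}$. Then $F$ satisfies the Hardy-Littlewood formula, and the hypersurface $F=0$ satisfies the Hasse principle and weak approximation.
\end{theorem}

So far as we know, the best condition previously available for this class of forms is the one for arbitrary forms, already when $A=3$. Our method continues to improve on the latter condition when there are far more than polynomially many monomials.

\begin{theorem}\label{theorem1.2}
The conclusions of Theorem \ref{theorem1.1} hold for every non-singular form of degree $k\ge3$ in $n$ variables having at most $M$ monomials, provided that
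$$\log n\ge4(\log M)^{2/3}(\log k)^{1/3}.$$
\end{theorem}

Thus $e^{o(k)}$ variables suffice whenever $\log M=o(k^{3/2}(\log k)^{-1/2})$. We obtain nothing new for a form in which all monomials of degree $k$ are present, and the problem of finding a polynomial bound for such forms remains open.

The quantity that really controls our argument is the \emph{width} of a polynomial, by which we mean the largest number of distinct variables occurring in any one of its monomials. Diagonal forms have width $1$. The forms of width at most $2$ are the sums
\begin{equation}\label{1.2}
\sum_{1\le i<j\le n}\Psi_{ij}(x_i,x_j),
\end{equation}
in which the $\Psi_{ij}$ are arbitrary binary forms of degree $k$. We state the next result for a system of $R$ forms. Such a system is \emph{non-singular} when its Jacobian matrix has rank $R$ at every non-zero complex solution, and in this setting the exponent $n-k$ in (\ref{1.1}) is to be replaced by $n-kR$.

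\begin{theorem}\label{theorem1.3}
Let $F_1,\ldots,F_R\in\dbZ[x_1,\ldots,x_n]$ be a non-singular system of forms of degree $k\ge3$ and width at most $w$. Suppose that
$$n\ge(Rk^{w+6})^{w+1}.$$
Then the system satisfies the Hardy-Littlewood formula, and the variety that it defines satisfies the Hasse principle and weak approximation.
\end{theorem}

For example, every non-singular form (\ref{1.2}) in at least $k^{24}$ variables is covered. We have not optimised the exponents, and our bounds are of interest for large $k$. The main difficulty in Theorem \ref{theorem1.3} is that the monomials of greatest width may form a degenerate expression, so that they supply no cancellation themselves and yet conceal the cancellation supplied by the others. When this does not happen a shorter argument is available, and it replaces the factor $2^k$ in Birch's theorem by $2^w$.

\begin{theorem}\label{theorem1.4}
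Suppose that $2\le w\le k-1$ and $n\ge w2^{w+1}k^4$. In the vector space of forms in $n$ variables of degree $k$ and width at most $w$, there is a non-empty Zariski open set all of whose integral members satisfy the conclusions of Theorem \ref{theorem1.1}.
\end{theorem}

Behind these results lies a sharp mean value estimate. Write $e(z)=e^{2\pi iz}$ and $\dbT=\dbR/\dbZ$, and put
$$S(\bfalp)=\sum_{\bfx\in P\calB\cap\dbZ^n}e(\alpha_1F_1(\bfx)+\cdots+\alpha_RF_R(\bfx)).$$

\begin{theorem}\label{theorem1.5}
Under the hypotheses of any one of Theorems \ref{theorem1.1}--\ref{theorem1.4}, with $R=1$ in the case of a single form, one has
$$\int_{\dbT^R}|S(\bfalp)|^\theta\d\bfalp\ll P^{\theta n-kR}\quad(\theta>\tfrac12).$$
\end{theorem}

A neighbourhood of $\bfalp=\bfzero$ already makes a contribution of this order, so the bound cannot be improved.

Our last application concerns rational linear spaces. When $d\ge2$, define forms $F_\bfi$ by means of the identity
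\begin{equation}\label{1.3}
F(t_1\bfx_1+\cdots+t_d\bfx_d)=\sum_{i_1+\cdots+i_d=k}F_\bfi(\bfx_1,\ldots,\bfx_d)t_1^{i_1}\cdots t_d^{i_d},
\end{equation}
and let $\calN_d(P)$ count the tuples $\bfx_1,\ldots,\bfx_d\in\dbZ^n\cap[-P,P]^n$ at which all of the $F_\bfi$ vanish. These are the tuples whose span lies on the hypersurface $F=0$.

\begin{theorem}\label{theorem1.6}
Let $F\in\dbZ[x_1,\ldots,x_n]$ be a non-singular form of degree $k\ge3$ and width at most $w$. Put $R=\binom{k+d-1}{k}$, and suppose that $n\ge(Rk^{w+6})^{w+1}$. Then there are constants $C\ge0$ and $\delta>0$ with
$$\calN_d(P)=CP^{dn-kR}+O(P^{dn-kR-\delta}).$$
One has $C>0$ when the forms $F_\bfi$ have a non-singular common zero over the reals and over every $p$-adic field.
\end{theorem}

For fixed $d$ and $w$ this condition is polynomial in $k$. A conclusion of this type for diagonal forms is \cite[Theorem 1.6]{PPW}. For arbitrary non-singular forms, Brandes \cite{Bra} requires a number of variables of order $k2^kR$.

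We now describe the argument informally. The first step is to show that $|S(\bfalp)|$ cannot be large at two points differing by $\bfa/p^j$, where $p$ is an auxiliary prime. This is a $p$-adic version of the repulsion principle of Rydin Myerson \cite{RM}, which has its origin in work of Bentkus and G\"otze \cite{BG}. Two differencing steps and a dilation reduce the matter to estimating sums of the shape
\begin{equation}\label{1.4}
\sum_\bfx e(\Phi(\bfx)/p+g(\bfx)).
\end{equation}
Here $\Phi$ is an integral polynomial of large rank modulo $p$, and $g$ is a real polynomial of lower degree about which we know only that its width is at most $w$. The use of dilated differences to reach a prime modulus, followed by Deligne's estimate and a bound for the measure of the set of large values, is also the strategy of \cite{DW}. If $g$ were absent then Deligne's estimate would finish the proof. One may remove $g$ by repeated differencing, as Brandes and Parsell \cite{BrP} do in a related problem, but the cost is exponential in the degree of $g$.

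The new idea is a procedure that removes $g$ in $w$ steps, each at a cost polynomial in $k$. We divide the variables into groups, and apply Vinogradov's method along lines in the first group, regarding the sum over all later groups as an unknown coefficient. This leads to an average over the solutions of the Vinogradov system of degree one less than that of $\Phi$. The few solutions that also satisfy the next equation yield a small saving while leaving the sum over the later groups intact, so these savings accumulate from one group to the next. For each remaining solution, the leading part of $\Phi$ on the first group survives, whereas the monomials of $g$ lying wholly within that group cancel. Every other monomial of $g$ has a variable outside the group, and so we are left with a sum (\ref{1.4}) in which $g$ has width at most $w-1$.

An exponential loss of the same kind arises in bounds for correlations with polynomials in complexity theory. For Boolean-valued polynomials it has recently been removed in \cite{CHLLTV}. That work does not treat real phases, and we make no use of it.

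In \S\ref{sec:2} we state our general theorem and deduce from it Theorems \ref{theorem1.1}--\ref{theorem1.3} and \ref{theorem1.6}. Auxiliary results are collected in \S\ref{sec:3}, and the sums (\ref{1.4}) are estimated in \S\ref{sec:4}. We establish the repulsion principle in \S\ref{sec:5}. Finally, in \S\ref{sec:6} we derive the mean value estimates and asymptotic formulae, and complete the proofs of Theorems \ref{theorem1.4} and \ref{theorem1.5}.

\section{Systems of small width}\label{sec:2}
It is convenient to measure width with respect to blocks of variables. Let $I_1,\ldots,I_N$ be disjoint subsets of $\{1,\ldots,n\}$, which we call \emph{blocks}. They need not cover $\{1,\ldots,n\}$. We say that a polynomial has \emph{width at most $w$ relative to these blocks} when each of its monomials involves variables from at most $w$ of the blocks. The polynomials with this property form a vector space that is closed under translations and dilations of the variables. We write $\dbC^I$ for the coordinate subspace on which $x_l=0$ for $l\notin I$, and $G|_I$ for the restriction of a polynomial $G$ to this subspace. The homogeneous part of $G$ of degree $\kappa$ is denoted by $G^{[\kappa]}$.

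Let $f_1,\ldots,f_R\in\dbZ[x_1,\ldots,x_n]$ be polynomials of degree $k\ge3$, and put $F_i=f_i^{[k]}$. We extend our earlier notation by writing
$$S(\bfalp)=\sum_{\bfx\in P\calB\cap\dbZ^n}e(\bfalp\cdot\bff(\bfx))\quad\text{and}\quad\calN(P)=\int_{\dbT^R}S(\bfalp)\d\bfalp,$$
so that $\calN(P)$ counts the integral zeros of $\bff$ in $P\calB$. Put
$$E(q,\bfa)=q^{-n}\sum_{\bfx\bmod q}e(\bfa\cdot\bff(\bfx)/q),\qquad W(\bfgam)=\int_\calB e(\bfgam\cdot\bfF(\bfx))\d\bfx,$$
and then define
$$\grS=\sum_{q=1}^\infty\sum_{\substack{\bfa\bmod q\\(q,\bfa)=1}}E(q,\bfa),\qquad\grJ=\int_{\dbR^R}W(\bfgam)\d\bfgam.$$

When $1\le w\le k$, we write
\begin{equation}\label{2.1}
N=R^wk^{w(w+5)}\quad\text{and}\quad B=4Rk^{2w+4}.
\end{equation}
We say that the system $\bff$ is \emph{$w$-admissible} when there are blocks $I_1,\ldots,I_N$ such that:
\begin{enumerate}
\item[(i)] each $f_i$ has width at most $w$ relative to these blocks, and
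\item[(ii)] for each block $I$ and each $\bfa\in\dbC^R\setminus\{\bfzero\}$, the cone
$$\{\bfx\in\dbC^I:\nabla(\bfa\cdot\bfF)(\bfx)=\bfzero\}$$
has codimension at least $B$ in $\dbC^I$.
\end{enumerate}
The gradient in (ii) is taken with respect to all $n$ variables. The following is our main theorem.

\begin{theorem}\label{theorem2.1}
Suppose that $\bff$ is $w$-admissible. Then for each $\theta>\frac12$ one has
\begin{equation}\label{2.2}
\int_{\dbT^R}|S(\bfalp)|^\theta\d\bfalp\ll P^{\theta n-kR}.
\end{equation}
Moreover $\grS$ and $\grJ$ converge absolutely, and for some $\delta>0$ one has
\begin{equation}\label{2.3}
\calN(P)=\grS\grJ P^{n-kR}+O(P^{n-kR-\delta}).
\end{equation}
One has $\grS>0$ when $\bff$ has a non-singular zero in $\dbZ_p^n$ for every prime $p$, and $\grJ>0$ when $\bfF$ has a non-singular zero in the interior of $\calB$.
\end{theorem}

For a non-singular system of forms $\bfF$, the Hasse principle and weak approximation follow in the usual way. Given non-zero solutions over all completions, scaled to be integral at the finite places, we apply the theorem to $\bff(\bfx)=\bfF(q\bfx+\bfc)$. Here $q$ and $\bfc$ are chosen so that $q\bfx+\bfc$ approximates finitely many of the $p$-adic solutions, and $\calB$ is a small box about a multiple of the real solution. The system $\bff$ is $w$-admissible whenever $\bfF$ is, and $\grS\grJ>0$.

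We now verify admissibility in three situations.

\smallskip
\noindent\emph{(a) Non-singular systems of small width.} Let $\bfF$ be a non-singular system of forms. When $\bfa\ne\bfzero$, the cone $\nabla(\bfa\cdot\bfF)=\bfzero$ meets the variety $\bfF=\bfzero$ only at the origin, and hence has dimension at most $R$. Condition (ii) therefore holds for any block containing $B+R$ indices. Since
$$N(B+R)\le R^wk^{w(w+5)}\cdot Rk^{2w+6}=(Rk^{w+6})^{w+1},$$
we obtain the following conclusion, in which one may replace $w$ by $k$ if $w>k$.

\begin{corollary}\label{corollary2.2}
Let $\bfF$ be a non-singular system of $R$ forms of degree $k\ge3$, and let $w$ be a natural number. Suppose that there is a set of $(Rk^{w+6})^{w+1}$ variables, no more than $w$ of which occur in any one monomial of $\bfF$. Then the conclusions of Theorem \ref{theorem2.1} hold for $\bfF$, as do the Hasse principle and weak approximation.
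\end{corollary}

This contains Theorem \ref{theorem1.3}.

\smallskip
\noindent\emph{(b) Sparse systems.} Suppose that at most $M$ monomials occur in $\bfF$. Put $m=(Rk^{w+6})^{w+1}$, and choose a set of $m$ of the $n$ variables uniformly at random. A given monomial involves more than $w$ of the chosen variables with probability at most
$$\binom{k}{w+1}(m/n)^{w+1}<(km/n)^{w+1}.$$
When $n\ge kmM^{1/(w+1)}$, some choice therefore meets the requirement of Corollary \ref{corollary2.2}.

\begin{corollary}\label{corollary2.3}
The conclusions of Corollary \ref{corollary2.2} hold for every non-singular system of $R$ forms of degree $k\ge3$ involving at most $M$ monomials, provided that for some integer $v\ge2$ one has
$$n\ge R^vk^{v^2+5v+1}M^{1/v}.$$
\end{corollary}

To deduce Theorem \ref{theorem1.1}, take $R=1$ and $v=\lceil2A\rceil$. Then $M^{1/v}\le n^{1/2}$, and
$$v^2+5v+1\le4A^2+14A+7\le25A^2.$$
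For Theorem \ref{theorem1.2}, write $M=k^{y^3}$, so that the hypothesis reads $n\ge k^{4y^2}$. A non-singular form contains a monomial divisible by $x_i^{k-1}$ for each $i$. Thus $M\ge n$, and so $y\ge4$. On taking $v=\lfloor y\rfloor$, we have $v\ge4y/5$, whence
$$v^2+5v+1+y^3/v\le\bigl(1+\tfrac54+\tfrac1{16}+\tfrac54\bigr)y^2<4y^2.$$
Corollary \ref{corollary2.3} therefore applies.

\smallskip
\noindent\emph{(c) Linear spaces.} Adopt the hypotheses of Theorem \ref{theorem1.6}, supposing as we may that $w\le k$. Choose $N$ disjoint subsets $I$ of $\{1,\ldots,n\}$, each having $B$ elements. With each of them associate the block consisting of the coordinates of $\bfx_1,\ldots,\bfx_d$ with index in $I$. Then the $R$ forms $F_\bfi$ satisfy (i).

Consider a non-trivial linear combination $G=\sum a_\bfi F_\bfi$. Let $\Lambda$ be the linear functional on forms of degree $k$ in $\bft$ that takes $t_1^{i_1}\cdots t_d^{i_d}$ to $a_\bfi$. The powers $(\bfxi\cdot\bft)^k$ span this space of forms, so there exist $\bfxi\in\dbC^d$ and an index $r$ with $\Lambda(t_r(\bfxi\cdot\bft)^{k-1})\ne0$. By differentiating (\ref{1.3}), we find that
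$$\frac{\partial G}{\partial x_{rl}}(\xi_1\bfx,\ldots,\xi_d\bfx)=\Lambda\bigl(t_r(\bfxi\cdot\bft)^{k-1}\bigr)\frac{\partial F}{\partial x_l}(\bfx)\quad(1\le l\le n).$$
Since $F$ is non-singular, the cone $\nabla G=\bfzero$ meets the $B$-dimensional space $\{(\xi_1\bfx,\ldots,\xi_d\bfx):\bfx\in\dbC^I\}$ only at the origin. This confirms (ii), and Theorem \ref{theorem1.6} follows from Theorem \ref{theorem2.1}.

\section{Preliminary lemmata}\label{sec:3}
Statements involving $\eps$ are asserted for every $\eps>0$. Implicit constants may depend on $\eps$, $\theta$, $\calB$ and the fixed system $\bff$, but never on $P$, $\bfalp$ or the prime $p$. A \emph{box of size $Y$} in $\dbZ^m$ is a product of $m$ intervals, each containing at most $Y$ integers.

Let $J_{s,\kappa}(T)$ denote the number of integral solutions of the system
$$t_1^j+\cdots+t_s^j=t_{s+1}^j+\cdots+t_{2s}^j\quad(1\le j\le\kappa)$$
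with $1\le t_i\le T$. We use Vinogradov's mean value theorem in the sharp form due to Bourgain, Demeter and Guth \cite{BDG} and Wooley \cite{Woo2019}.

\begin{lemma}\label{lemma3.1}
When $2s\ge\kappa(\kappa+1)$, one has $J_{s,\kappa}(T)\ll T^{2s-\kappa(\kappa+1)/2+\eps}$.
\end{lemma}

When $\Psi$ is an integral form in $m$ variables, we write $\rho_p(\Psi)$ for the codimension in $\overline\dbF_p^{\,m}$ of the set of zeros of $\nabla\Psi$.

\begin{lemma}\label{lemma3.2}
Let $p>\kappa\ge2$, and let $\Phi\in\dbZ[x_1,\ldots,x_m]$ have degree at most $\kappa$, with $\rho_p(\Phi^{[\kappa]})\ge\rho$. Then for every box $\calC$ of size $Y\ge p$, one has
$$\sum_{\bfx\in\calC}e(\Phi(\bfx)/p)\ll_{m,\kappa,\eps}Y^mp^{-\rho/2+\eps}.$$
\end{lemma}

\begin{proof}
Katz's extension \cite[Theorem 4]{Kat} of Deligne's estimate \cite[Th\'eor\`eme 8.4]{Del} shows that the complete sum of $e((\Phi(\bfx)+\bfxi\cdot\bfx)/p)$ over $\bfx$ modulo $p$ is $O_{m,\kappa}(p^{m-\rho/2})$, uniformly in $\bfxi\in\dbZ^m$. The lemma follows by completing the sum, since
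$$p^{-m}\sum_{\bfxi\bmod p}\Bigl|\sum_{\bfx\in\calC}e(-\bfxi\cdot\bfx/p)\Bigr|\ll(Y/p+\log p)^m.\qedhere$$
\end{proof}

Next we record van der Corput's inequality with dilated shifts (compare \cite[Lemma 2.2]{DW}).

\begin{lemma}\label{lemma3.3}
Let $\phi:\dbZ^n\to\dbC$ be supported in $[-P,P]^n$, let $I\subseteq\{1,\ldots,n\}$, and let $u\ge0$ be an integer with $p^{u+1}\le P$. Then
$$\Bigl|\sum_\bfx\phi(\bfx)\Bigr|^2\ll P^np^{-|I|}\sum_{\bfh}\Bigl|\sum_\bfx\phi(\bfx+p^u\bfh)\overline{\phi(\bfx)}\Bigr|,$$
where $\bfh$ runs over the integral vectors supported on $I$ with $\max|h_l|<p$.
\end{lemma}

\begin{proof}
Replace $\bfx$ by $\bfx+p^u\bfh$, and average over the vectors $\bfh$ supported on $I$ with $0\le h_l<p$. Only $O(P^n)$ values of $\bfx$ contribute. Now apply Cauchy's inequality in $\bfx$ and expand the square.
\end{proof}

The restriction of a non-singular form to a block may be very singular. The next lemma shows that this defect is repaired by differentiating once in a general direction. It is a relative version of \cite[Lemma 1]{BHB}. We use the following standard fact. Suppose that a constructible family of subsets of affine space is defined over $\dbZ$, and that all of its complex members have dimension at most $r$. Then the same is true over $\overline\dbF_p$ for all large $p$, and each member has $O(p^r)$ points over $\dbF_p$, with a constant depending only on the family (see \cite[Lemma 1]{LW} for the last assertion).

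\begin{lemma}\label{lemma3.4}
Suppose that $\bff$ is $w$-admissible and that $p$ is sufficiently large. Let $\bfa\in\dbZ^R$ be non-zero modulo $p$, and put $G=\bfa\cdot\bfF$. Then for all but $O(p^{n-B/2})$ of the vectors $\bfh$ modulo $p$, one has
\begin{equation}\label{3.1}
\rho_p\bigl((\bfh\cdot\nabla G)|_I\bigr)\ge B/2\quad\text{for every block $I$.}
\end{equation}
The implicit constant is independent of $\bfa$.
\end{lemma}

\begin{proof}
Fix a block $I$, and put $m=|I|$. We first work over $\dbC$, with an arbitrary vector $\bfa\ne\bfzero$. Let $\pi:\dbC^I\to\dbC^n$ be the restriction of the map $\nabla G$, and let $X_r$ be the closed cone in $\dbC^I$ on which the differential of $\pi$ has rank at most $r$. Consider an irreducible component $X$ of $X_r$. By generic smoothness, the image $\pi(X)$ has dimension at most $r$. The fibre $X\cap\pi^{-1}(\bfzero)$ contains the origin, and therefore has dimension at least $\dim X-r$. Condition (ii) now shows that
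$$\dim X_r\le m-B+r.$$

Let $Z$ be the set of pairs $(\bfh,\bfx)\in\dbC^n\times\dbC^I$ such that the gradient of $\bfh\cdot\pi$ vanishes at $\bfx$. If the differential of $\pi$ has rank $r$ at $\bfx$, then the corresponding vectors $\bfh$ form a linear space of dimension $n-r$. Hence $\dim Z\le n+m-B$. It follows that the set $\calE_\bfa$ of vectors $\bfh$, over which the fibre of $Z$ has dimension exceeding $m-B/2$, has dimension at most $n-B/2$.

The sets $\calE_\bfa$ with $\bfa\ne\bfzero$ form a constructible family defined over $\dbZ$. Its members in characteristic $p$ consist of the vectors $\bfh$ for which the inequality in (\ref{3.1}) fails for the block $I$. The lemma follows on summing over the blocks.
\end{proof}

\section{The reduction of width}\label{sec:4}
In this section we prove the estimate on which the paper rests. No condition is imposed on the coefficients of the polynomial $g$, nor on the width of $\Phi$.

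\begin{theorem}\label{theorem4.1}
Let $\kappa\ge2$, $w\ge0$ and $\tau\ge1$ be integers, and put $D=\kappa(\kappa+1)$. Suppose that the variables $x_1,\ldots,x_m$ are partitioned into at least $\tau^wD^{w(w+1)/2}$ blocks. Let $p$ be a prime, and let $\Phi\in\dbZ[\bfx]$ be a polynomial of degree at most $\kappa$ with
\begin{equation}\label{4.1}
\rho_p\bigl(\Phi^{[\kappa]}|_I\bigr)\ge2\tau D^w\quad\text{for every block $I$.}
\end{equation}
Let $g\in\dbR[\bfx]$ have degree less than $\kappa$, and width at most $w$ relative to the blocks. Then for every box $\calC$ of size $Y\ge p^{1+w/\kappa}$, one has
$$\sum_{\bfx\in\calC}e(\Phi(\bfx)/p+g(\bfx))\ll Y^mp^{-\tau+\eps},$$
where the implicit constant depends only on $m$, $\kappa$, $w$, $\tau$ and $\eps$.
\end{theorem}

\begin{proof}
We may suppose that $p\ge D$. We argue by induction on $w$, proving the assertion for all $\tau$ and $m$ simultaneously. When $w=0$ the polynomial $g$ is constant. We then fix the variables outside one block $I$, and apply Lemma \ref{lemma3.2} to the remaining sum, in which the part of degree $\kappa$ is $\Phi^{[\kappa]}|_I$.

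Suppose now that $w\ge1$, and put $L=\tau D$. Observe that
\begin{equation}\label{4.2}
\tau^wD^{w(w+1)/2}=L\cdot L^{w-1}D^{w(w-1)/2}\quad\text{and}\quad2\tau D^w=2LD^{w-1}.
\end{equation}
We distribute the blocks into $L$ groups, each containing at least $L^{w-1}D^{w(w-1)/2}$ blocks. Write $\bfx=(\bfx_1,\ldots,\bfx_L)$ accordingly, with $\bfx_j\in\dbZ^{m_j}$. Let $\phi(\bfx)$ be equal to $e(\Phi(\bfx)/p+g(\bfx))$ on $\calC$, and to $0$ elsewhere. For $0\le j\le L$, define
$$\eta_j=\max_{\bfx_1,\ldots,\bfx_j}Y^{-(m_{j+1}+\cdots+m_L)}\Bigl|\sum_{\bfx_{j+1},\ldots,\bfx_L}\phi(\bfx_1,\ldots,\bfx_L)\Bigr|.$$
Then $\eta_L\le1$, and our task is to bound $\eta_0$. We shall prove that
\begin{equation}\label{4.3}
\eta_{j-1}^D\ll p^\eps(p^{-1}\eta_j^D+p^{-L})\quad(1\le j\le L).
\end{equation}
By applying this relation $L$ times we obtain $\eta_0^D\ll p^{-L+\eps}$, and since $L=\tau D$, the theorem follows.

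Fix $j$, and fix a vector $\bfz=(\bfx_1,\ldots,\bfx_{j-1})$ at which the maximum defining $\eta_{j-1}$ is attained. Write $\bfy$ for $(\bfx_{j+1},\ldots,\bfx_L)$ and $m'$ for the number of its coordinates. For $\bfx\in\dbZ^{m_j}$, put
\begin{equation}\label{4.4}
\Theta(\bfx)=Y^{-m'}\sum_\bfy\phi(\bfz,\bfx,\bfy).
\end{equation}
This function is supported on a box of size $Y$, and
\begin{equation}\label{4.5}
|\Theta(\bfx)|\le\eta_j,\qquad\eta_{j-1}=Y^{-m_j}\Bigl|\sum_\bfx\Theta(\bfx)\Bigr|.
\end{equation}
Let
$$T=\lfloor(p/D)^{1/\kappa}\rfloor\quad\text{and}\quad H=\lceil Y/T\rceil,$$
so that $T^\kappa\asymp p$, $HT\le2Y$ and $H\ge p^{1+(w-1)/\kappa}$. In what follows $\bfh$ runs over $\{1,\ldots,H\}^{m_j}$. We have
$$\sum_\bfx\Theta(\bfx)=\sum_\bfc H^{-m_j}\sum_\bfh T^{-1}\sum_{t=1}^T\Theta(\bfc+t\bfh),$$
and only $O(Y^{m_j})$ vectors $\bfc$ contribute. By (\ref{4.5}) and H\"older's inequality, there is therefore a vector $\bfc$ for which
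\begin{equation}\label{4.6}
\eta_{j-1}^D\ll T^{-D}H^{-m_j}\sum_\bfh\Bigl|\sum_{t=1}^T\Theta(\bfc+t\bfh)\Bigr|^D.
\end{equation}

Put $s=D/2$ and $K=\frac12\kappa(\kappa-1)$. Let $\sigma_i=1$ for $1\le i\le s$ and $\sigma_i=-1$ for $s<i\le D$, and let $\calV$ be the set of tuples $\bft\in\{1,\ldots,T\}^D$ with
\begin{equation}\label{4.7}
\sum_{i=1}^D\sigma_it_i^l=0\quad(0\le l\le\kappa-1).
\end{equation}
Expand the $s$th power of the inner sum in (\ref{4.6}), and collect the terms according to the values of $t_1^l+\cdots+t_s^l$ for $1\le l\le\kappa-1$. There are $O(T^K)$ possible sets of values, so Cauchy's inequality yields
\begin{equation}\label{4.8}
\eta_{j-1}^D\ll T^{K-D}\sum_{\bft\in\calV}|\Upsilon(\bft)|,
\end{equation}
where
$$\Upsilon(\bft)=H^{-m_j}\sum_\bfh\prod_{i=1}^s\Theta(\bfc+t_i\bfh)\overline{\Theta(\bfc+t_{s+i}\bfh)}.$$

We divide $\calV$ into two parts according to the value of
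$$\lambda(\bft)=\sum_{i=1}^D\sigma_it_i^\kappa.$$
By Lemma \ref{lemma3.1}, the number of tuples $\bft\in\calV$ with $\lambda(\bft)=0$ is $J_{s,\kappa}(T)\ll T^{D-K-\kappa+\eps}$. For these we use the bound $|\Upsilon(\bft)|\le\eta_j^D$ supplied by (\ref{4.5}). Their contribution to the right hand side of (\ref{4.8}) is thus $O(p^{-1+\eps}\eta_j^D)$. Since Lemma \ref{lemma3.1} also shows that $\calV$ has $J_{s,\kappa-1}(T)\ll T^{D-K+\eps}$ elements, the proof of (\ref{4.3}) will be complete once we show that
\begin{equation}\label{4.9}
\Upsilon(\bft)\ll p^{-L+\eps}\quad(\bft\in\calV,\ \lambda(\bft)\ne0).
\end{equation}

Fix such a tuple $\bft$. Since $0<|\lambda(\bft)|\le sT^\kappa<p$, the integer $\lambda(\bft)$ is not divisible by $p$. Substitute (\ref{4.4}) into each of the $D$ factors of $\Upsilon(\bft)$. At most $Y^{Dm'}$ choices of the vectors $\bfy_1,\ldots,\bfy_D$ so introduced make a contribution. For one of these choices, therefore, we have
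\begin{equation}\label{4.10}
|\Upsilon(\bft)|\le H^{-m_j}\Bigl|\sum_{\bfh\in\calC^*}e(\Phi^*(\bfh)/p+g^*(\bfh))\Bigr|,
\end{equation}
where
$$\Phi^*(\bfh)=\sum_{i=1}^D\sigma_i\Phi(\bfz,\bfc+t_i\bfh,\bfy_i),\qquad g^*(\bfh)=\sum_{i=1}^D\sigma_ig(\bfz,\bfc+t_i\bfh,\bfy_i).$$
Here $\calC^*$ is the set of $\bfh$ for which all of the points $(\bfz,\bfc+t_i\bfh,\bfy_i)$ lie in $\calC$, and this is a box of size $H$.

The part of $\Phi^*$ of degree $\kappa$ is $\lambda(\bft)\Phi^{[\kappa]}(\bfzero,\bfh,\bfzero)$. Hence $\Phi^*$ satisfies (\ref{4.1}) for every block in the $j$th group. The polynomial $g^*$ has degree less than $\kappa$, and we claim that its width relative to these blocks is at most $w-1$. Write
$$g(\bfz,\bfx,\bfy)=g_0(\bfx)+g_1(\bfz,\bfx,\bfy),$$
where $g_0$ is the sum of the terms of $g$ involving no variable outside the $j$th group. As a function of $t$, the expression $g_0(\bfc+t\bfh)$ is a polynomial of degree at most $\kappa-1$. By (\ref{4.7}), it follows that $g_0$ contributes nothing to $g^*$. Each monomial of $g_1$ involves a block outside the $j$th group, and so involves at most $w-1$ blocks within it. This remains true after the substitutions defining $g^*$, and the claim follows.

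In view of (\ref{4.2}) and the lower bound for $H$, we may now apply the inductive hypothesis to the sum in (\ref{4.10}), with $w-1$ in place of $w$ and $L$ in place of $\tau$. This gives (\ref{4.9}), and completes the proof of the theorem.
\end{proof}

\section{The repulsion step}\label{sec:5}
We say that the system $\bff$ has the \emph{repulsion property} when the following holds for every sufficiently large prime $p$. Whenever $j$ is a natural number with
\begin{equation}\label{5.1}
p^{j-1}\le P^kp^{-k^2},
\end{equation}
and $\bfa\in\dbZ^R$ is non-zero modulo $p$, one has
\begin{equation}\label{5.2}
|S(\bfalp)S(\bfalp+\bfa/p^j)|<P^{2n}p^{-4k^2R}\quad(\bfalp\in\dbT^R).
\end{equation}

We begin with two observations common to both lemmata of this section. First, write $j-1=kv+i$ with $0\le i\le k-1$, and put $u=v+i$. It follows from (\ref{5.1}) that
\begin{equation}\label{5.3}
u+(k-1)v=j-1\quad\text{and}\quad p^{v+1}\le p^{u+1}\le p^{v+k}\le P.
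\end{equation}
Second, the product $S(\bfalp+\bfa/p^j)\overline{S(\bfalp)}$ is a sum over pairs $\bfx$ and $\bfx+\bfy$, with phase
$$\psi(\bfx)=p^{-j}\bfa\cdot\bff(\bfx)+\bfalp\cdot(\bff(\bfx)-\bff(\bfx+\bfy)).$$
There are $O(P^n)$ choices for $\bfy$. For one of them, and some box $\calC\subseteq[-P,P]^n$, we therefore have
\begin{equation}\label{5.4}
|S(\bfalp)S(\bfalp+\bfa/p^j)|\ll P^n|U|,\quad\text{where}\quad U=\sum_{\bfx\in\calC}e(\psi(\bfx)).
\end{equation}
The real polynomial $\psi$ satisfies any bound on width that is satisfied by all of the $f_i$, and $\psi^{[k]}=p^{-j}\bfa\cdot\bfF$.

\begin{lemma}\label{lemma5.1}
Every $w$-admissible system has the repulsion property.
\end{lemma}

\begin{proof}
Put $G=\bfa\cdot\bfF$ and $\tau=Rk^4$. By Lemma \ref{lemma3.3}, one has
\begin{equation}\label{5.5}
|U|^2\ll P^np^{-n}\sum_{\max|h_l|<p}|U_\bfh|,
\end{equation}
where $U_\bfh$ is a sum over a box in $[-P,P]^n$ with phase $\psi(\bfx+p^u\bfh)-\psi(\bfx)$. This phase has width at most $w$ and degree at most $k-1$, and its part of degree $k-1$ is $p^{u-j}\bfh\cdot\nabla G$.

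Suppose that $\bfh$ satisfies (\ref{3.1}). Let $I^*$ be the union of the blocks, and put $m=|I^*|$. In the sum $U_\bfh$ we fix the variables outside $I^*$, and write the vector of remaining variables as $\bfc+p^v\bfz$, with $\bfc$ running over the residue classes modulo $p^v$. Then $\bfz$ runs over a box of size $Y=3P/p^v$. By (\ref{5.3}), the phase takes the shape
$$(\bfh\cdot\nabla G)|_{I^*}(\bfz)/p+g(\bfz),$$
where $g$ is a real polynomial of degree at most $k-2$ and width at most $w$.

We apply Theorem \ref{theorem4.1} with $\kappa=k-1$. Since $D\le k^2$, we see from (\ref{2.1}) that $N\ge\tau^wD^{w(w+1)/2}$ and $B/2\ge2\tau D^w$. Also, since $w\le k$ and $k\ge3$, we have $Y\ge p^k\ge p^{1+w/\kappa}$. Each sum over $\bfz$ is therefore $O(Y^mp^{-\tau+\eps})$, and hence $U_\bfh\ll P^np^{-\tau+\eps}$.

By Lemma \ref{lemma3.4}, there are $O(p^{n-B/2})$ remaining vectors $\bfh$ in (\ref{5.5}), and for these we estimate $U_\bfh$ trivially. As $B/2\ge\tau$, we conclude that $U\ll P^np^{-\tau/2+\eps}$. But $\tau/2\ge\frac92k^2R$, and so (\ref{5.2}) follows from (\ref{5.4}) when $p$ is large.
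\end{proof}

We turn to the setting of Theorem \ref{theorem1.4}, in which width is again measured in single variables. Put $m=2^{w+1}k^4$ and $\ell=k-w+1$, so that $2\le\ell\le k-1$. Fix disjoint sets $K_1,\ldots,K_w\subseteq\{1,\ldots,n\}$, each having $m$ elements. Given a form $F$ of degree $k$ and an index $l\in K_w$, let $C_l(\bfh_1,\ldots,\bfh_{w-1})$ be the multilinear form on $\dbC^{K_1}\times\cdots\times\dbC^{K_{w-1}}$ in which the coefficient of $h_{1,i_1}\cdots h_{w-1,i_{w-1}}$ is that of $x_{i_1}\cdots x_{i_{w-1}}x_l^\ell$ in $F$. We call $F$ \emph{general} when it is non-singular and the common zeros of the $m$ forms $C_l$ have codimension $m$.

Both conditions are Zariski open in the space of forms of width at most $w$. The first holds for $x_1^k+\cdots+x_n^k$. The second holds for a sum of $m$ monomials $x_{i_1}\cdots x_{i_{w-1}}x_l^\ell$ of the above type, no two of which share a variable. The general forms thus make up a non-empty open set.

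\begin{lemma}\label{lemma5.2}
Let $2\le w\le k-1$, and let $f$ be an integral polynomial of degree $k$ and width at most $w$ whose leading form is general. Then $f$ has the repulsion property.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lemma3.3} to the sum $U$ in (\ref{5.4}) a total of $w-1$ times, with the shifts $p^u\bfh_1,p^v\bfh_2,\ldots,p^v\bfh_{w-1}$, where $\bfh_r$ is supported on $K_r$. With the aid of Cauchy's inequality, we obtain
\begin{equation}\label{5.6}
|P^{-n}U|^{2^{w-1}}\ll p^{-(w-1)m}\sum_\bfh P^{-n}|U_\bfh|,
\end{equation}
in which $\bfh=(\bfh_1,\ldots,\bfh_{w-1})$, and $U_\bfh$ is a sum over a box with the differenced phase.

A monomial of $\psi$ survives the differencing only if it has a variable in each of $K_1,\ldots,K_{w-1}$, and it then has at most one variable in $K_w$. When the variables outside $K_w$ are fixed, the sum $U_\bfh$ therefore factorises into sums over the single variables $x_l$ with $l\in K_w$. The phase has degree at most $\ell$ in $x_l$, and only $\psi^{[k]}$ contributes to the coefficient of $x_l^\ell$. On writing $x_l=c+p^vz$, we find from (\ref{5.3}) that the coefficient of $z^\ell$ is
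$$aC_l(\bfh)p^{u+(w-2)v+\ell v-j}=aC_l(\bfh)/p.$$

Suppose that $p\nmid C_l(\bfh)$. We split the range of $z$ into intervals of length $X\le p$, and apply Weyl's inequality, in the form given in \cite[Theorem 5]{Bou} when $\ell\ge3$. Each interval contributes
$$\ll X^{1+\eps}(p^{-1}+X^{-1}+pX^{-\ell})^{1/(\ell(\ell-1))}\ll p^{1-\sigma},$$
where $\sigma=(k-1)^{-2}$. There are $O(P/p)$ intervals in all, so the sum over $x_l$ is $O(Pp^{-\sigma})$. It follows that when exactly $r$ of the integers $C_l(\bfh)$ are divisible by $p$, one has $U_\bfh\ll P^np^{-(m-r)\sigma}$.

The forms $C_l$ are homogeneous, so any $r$ of them define a cone of codimension $r$. For large $p$, the proportion of the vectors $\bfh$ in (\ref{5.6}) for which $r$ of them vanish modulo $p$ is therefore $O(p^{-r})$. The right hand side of (\ref{5.6}) is thus $O(p^{-m\sigma})$. Since $2^{1-w}m\sigma=4k^4/(k-1)^2>4k^2$, the bound (\ref{5.2}) follows from (\ref{5.4}).
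\end{proof}

\section{Mean values and asymptotic formulae}\label{sec:6}
The repulsion property limits the measure of the set on which $S(\bfalp)$ is large, because many translates of this set must be disjoint.

\begin{lemma}\label{lemma6.1}
Suppose that $\bff$ has the repulsion property. Then for $0<\eta\le1$, the set $\calL(\eta)=\{\bfalp\in\dbT^R:|S(\bfalp)|\ge\eta P^n\}$ has measure $O(\eta^{-1/2}P^{-kR})$. Consequently, the estimate (\ref{2.2}) holds for each $\theta>\frac12$.
\end{lemma}

\begin{proof}
By Bertrand's postulate there is a prime $p$, large enough for the repulsion property to apply, with
$$\eta^{-1}\le p^{2k^2R}\ll\eta^{-1}.$$
It suffices to show that $\calL(\eta)$ has measure at most $p^{k^2R}P^{-kR}$. This is trivial when $p^k>P$. Otherwise, let $J$ be the largest natural number $j$ satisfying (\ref{5.1}), so that $p^J>P^kp^{-k^2}$. Every non-zero element of the group $p^{-J}\dbZ^R/\dbZ^R$ has the shape $\bfa/p^j$, with $1\le j\le J$ and $\bfa$ non-zero modulo $p$. By (\ref{5.2}), no two points of $\calL(\eta)$ differ by such an element. The $p^{JR}$ translates of $\calL(\eta)$ by this group are therefore disjoint, and so the measure of $\calL(\eta)$ is at most $p^{-JR}<p^{k^2R}P^{-kR}$.

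Since $S(\bfalp)\ll P^n$, the estimate (\ref{2.2}) follows on summing over $\eta=2^{-i}$ with $i\ge0$.
\end{proof}

Let $V^*$ be the set of points of $\dbC^n$ at which the Jacobian matrix of $\bfF$ has rank less than $R$. With Lemma \ref{lemma6.1} in hand, any power saving on the minor arcs is enough, and Birch's own estimate provides one as soon as $V^*\ne\dbC^n$. We deduce the convergence of $\grS$ and $\grJ$ from the resulting minor arc bound, in the manner of \cite{RM} and \cite[\S4]{DW}.

\begin{lemma}\label{lemma6.2}
Suppose that $\bff$ has the repulsion property and that $\dim V^*<n$. Then all of the conclusions of Theorem \ref{theorem2.1} hold.
\end{lemma}

\begin{proof}
Consider triples $(q,\bfa,\bfgam)$ in which $q\ge1$, the vector $\bfa$ is taken modulo $q$ with $(q,\bfa)=1$, and $\bfgam\in\dbR^R$. Define the \emph{height} of such a triple to be $\max\{q,|\gamma_1|,\ldots,|\gamma_R|\}$. Let $\grM(Q)$ be the set of points $\bfa/q+P^{-k}\bfgam$ of $\dbT^R$ arising from triples of height at most $Q$. We take $Q=P^{1/(2R+4)}$. When $P$ is large, distinct triples of height at most $Q$ give distinct points.

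Birch's form of Weyl's inequality \cite[Lemma 4.3]{Bir} shows that for fixed $\Delta\in(0,1]$, whenever $\bfalp\notin\grM(P^\Delta)$, one has
$$S(\bfalp)\ll P^{n-\nu\Delta+\eps},\quad\text{where}\quad\nu=\frac{n-\dim V^*}{2^{k-1}(k-1)R}>0.$$
Terms of lower degree in $\bff$ play no part in its proof, since they are removed by the differencing. We combine the fourth root of this bound with the case $\theta=\frac34$ of (\ref{2.2}). Thus, for some $\delta_1\in(0,1)$, we have
\begin{equation}\label{6.1}
\int_{\dbT^R\setminus\grM(Q^{1/2})}|S(\bfalp)|\d\bfalp\ll P^{n-kR}Q^{-\delta_1}.
\end{equation}

For a triple of height at most $Q$, we divide the sum $S$ into residue classes modulo $q$ and compare each part with an integral, as in \cite[Lemma 5.1]{Bir}. This gives
\begin{equation}\label{6.2}
P^{-n}S(\bfa/q+P^{-k}\bfgam)=E(q,\bfa)W(\bfgam)+O(Q^2/P).
\end{equation}
When summed over $q$ and $\bfa$, and integrated over $\bfgam$, the error term contributes $O(Q^{2R+3}/P)=O(Q^{-1})$. The triples with height in $(Q^{1/2},Q]$ give points outside $\grM(Q^{1/2})$. It therefore follows from (\ref{6.1}) and (\ref{6.2}) that the total mass of $|E(q,\bfa)W(\bfgam)|$ on these triples is $O(Q^{-\delta_1})$.

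The last statement does not involve $P$, and holds for all large $Q$. By applying it with $Q^2,Q^4,Q^8,\ldots$ in place of $Q$, we see that the total mass on all triples of height exceeding $Q$ is also $O(Q^{-\delta_1})$. Now $E(1,\bfzero)=1$, and $W$ is continuous with $W(\bfzero)>0$, so both $\grS$ and $\grJ$ converge absolutely. On integrating (\ref{6.2}) over $\grM(Q)$, and using (\ref{6.1}) on the complement, we obtain
$$\calN(P)=P^{n-kR}\bigl(\grS\grJ+O(Q^{-\delta_1})\bigr).$$
This is (\ref{2.3}).

By absolute convergence and multiplicativity, the series $\grS$ is the absolutely convergent product of the $p$-adic densities of $\bff=\bfzero$. Hensel's lemma shows that each density is positive when there is a non-singular zero in $\dbZ_p^n$. Finally, the function $W$ is the Fourier transform of the image under $\bfF$ of Lebesgue measure on $\calB$. Since $W$ is integrable, this image has a continuous density, whose value at the origin is $\grJ$. When $\bfF$ has a non-singular zero in the interior of $\calB$, the implicit function theorem shows that this density is bounded below by a positive constant near the origin. Hence $\grJ>0$, and the proof of the lemma is complete.
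\end{proof}

We can now prove Theorem \ref{theorem2.1}. Suppose that $\bff$ is $w$-admissible. The codimension of a cone does not increase on passing to a linear subspace, so by (ii) each of the cones $\nabla(\bfa\cdot\bfF)=\bfzero$ has codimension at least $B$ in $\dbC^n$. The set $V^*$ is the union of these cones over $\bfa\in\dbP^{R-1}$, and hence
$$\dim V^*\le n-B+R-1<n.$$
Theorem \ref{theorem2.1} thus follows from Lemmata \ref{lemma5.1} and \ref{lemma6.2}.

When $F$ is a general form of width at most $w$, one has $V^*=\{\bfzero\}$. Lemmata \ref{lemma5.2} and \ref{lemma6.2} then apply to $F$ and to each of the polynomials $F(q\bfx+\bfc)$, and Theorem \ref{theorem1.4} follows as in \S\ref{sec:2}. Finally, we have verified the repulsion property under the hypotheses of each of Theorems \ref{theorem1.1}--\ref{theorem1.4}, and so Theorem \ref{theorem1.5} is a consequence of Lemma \ref{lemma6.1}.

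\end{document}
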